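# The discrete series in the cohomology of basic local shtuka spaces for GLₙ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nguyen computed the cohomology of the basic unramified Rapoport–Zink spaces of EL type whose cocharacter is a central twist of the Lubin–Tate cocharacter. We remove the restriction on the cocharacter. For every finite extension $F/\mathbb Q_p$ and every basic local shtuka space for $\mathrm{Res}_{F/\mathbb Q_p}\mathrm{GL}_n$, we compute the contribution of each discrete series representation, and of each irreducible representation with the same cuspidal support. The answer is given degree by degree, with the Weil group action and its monodromy.

## 1. Introduction

Fix a prime $\ell\ne p$, put $\Lambda=\overline{\mathbb Q}_\ell$, and fix $\sqrt p\in\Lambda$. Let $F\subset\overline{\mathbb Q}_p$ be finite over $\mathbb Q_p$, and let $G=\mathrm{Res}_{F/\mathbb Q_p}\mathrm{GL}_n$. Then $\mathrm{Bun}_G=\mathrm{Bun}_n$ is the stack of rank $n$ bundles on the Fargues–Fontaine curve of $F$.

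Let $\mathcal E_d$ be the semistable bundle of rank $n$ and degree $d$. Put $G_d=\mathrm{Aut}(\mathcal E_d)$, an inner form of $G_0=\mathrm{GL}_n(F)$, and let $j_d:[*/G_d]\to\mathrm{Bun}_n$ be the open immersion.

Let $E/\mathbb Q_p$ be finite, let $V$ be an algebraic representation of $\widehat G\rtimes W_E$, and let $T_V$ be its Hecke operator. For a smooth representation $\rho$ of $G_d$ we study the complex of $G_{d'}\times W_E$-representations
$$R\Gamma(d,d',V)[\rho]:=j_{d'}^*T_Vj_{d!}\rho\;\cong\;R\Gamma_c(\mathrm{Sht},\mathrm{IC}_V)\otimes^{\mathbb L}_{G_d}\rho .$$
Here $\mathrm{Sht}$ is the tower of modifications from $\mathcal E_d$ to $\mathcal E_{d'}$ [FS, IX.3]. If $V$ is minuscule, then $\mathrm{IC}_V=\Lambda[D](D/2)$ with $D=\dim\mathrm{Sht}$. The basic Rapoport–Zink towers of EL type for $G$ occur with $d'=0$ and $V$ minuscule [SW, Lecture 24].

### 1.1. Previous results

* Boyer [Bo] computed the cohomology of the Lubin–Tate tower. Dat [Da] determined the equivariant complex and its monodromy.
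* Nguyen [N1] proved that a central twist of the cocharacter only twists the shtuka space. He deduced the cohomology for $F$ unramified and signatures $(1,n-1),(p_1,q_1),\dots,(p_k,q_k)$ with $p_iq_i=0$.
* For general cocharacters, Fargues [Fa], Shin [Sh] and Hansen–Kaletha–Weinstein [HKW] obtained formulas for alternating sums.
* Individual degrees are known for all $V$ when the semisimple parameter of $\rho$ is irreducible (Anschütz–Le Bras [AL], Hansen [H1]) or sufficiently generic (Nguyen [N2], Zou [Zo]). These hypotheses exclude parameters containing both $\sigma$ and $\sigma(1)$, hence all discrete parameters with nonzero monodromy.
* Yang [Ya] proved that the basic tower of signature $(2,n-2)$ over $\mathbb Q_p$ is Stein for odd $n$. This gives vanishing below the middle degree in that case.

The categorical local Langlands conjecture predicts that generalized Steinberg representations correspond to shifted line bundles on $\mathbb A^{s-1}/\mathbb G_m^s$. It therefore predicts formulas of the kind proved here; see [He] and [H2, §3]. That picture guided our statement. Hansen and Mann [HM] reduce the conjecture for $\mathrm{GL}_n$ to a compatibility with Eisenstein series. We assume neither the conjecture nor that compatibility.

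### 1.2. Notation

Normalize the local Langlands correspondence so that $|\cdot|$ corresponds to $\Lambda(1)$. Write $\times$ for normalized induction from a block upper triangular parabolic.

Let $n=gs$ and let $\tau$ be an irreducible cuspidal representation of $\mathrm{GL}_g(F)$. For $1\le i\le s$, let $\sigma_i$ be the parameter of $\tau_i=\tau|\det|^{i-(s+1)/2}$, so that $\sigma_{i+1}=\sigma_i(1)$. Put
$$\phi=\sigma_1\oplus\dots\oplus\sigma_s,\qquad \Delta_d=\{\,0<i<s: id/s\in\mathbb Z\,\}.$$

We recall the irreducible representations of $G_d$ with semisimple parameter $\phi$ ([Ze], [Ta], [Da, §2]). They are the $\pi^d_I$ for $I\subset\Delta_d$. The representation $\pi_\emptyset^d$ is the Jacquet–Langlands transfer of $\mathrm{St}:=\mathrm{St}_s(\tau)=\pi^0_\emptyset$. It is cuspidal exactly when $\gcd(d,s)=1$. Every essentially square-integrable representation of $G_d$ is of the form $\pi^d_\emptyset$ for some $(s,\tau)$.

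The labels are fixed recursively. Let $i\in\Delta_d\setminus I$. Let $\pi',\pi''$ be the representations attached to the intervals $[1,i]$ and $[i+1,s]$, the degrees $id/s$ and $d-id/s$, and the two parts of $I$. Then there are nonsplit exact sequences
$$0\to\pi^d_{I\cup\{i\}}\to\pi'\times\pi''\to\pi^d_I\to0,\qquad
0\to\pi^d_I\to\pi''\times\pi'\to\pi^d_{I\cup\{i\}}\to0. \tag{1}$$

Let $e_i$ be the standard basis of $\mathbb Z^s$, and put $\alpha_i=e_i-e_{i+1}$. For $\chi\in\mathbb Z^s$ and $0<i<s$, define
$$|\chi|=\sum_m\chi_m,\qquad \delta_i(\chi)=\chi_1+\dots+\chi_i-\frac{i|\chi|}{s},$$
$$J(\chi)=\{i:\delta_i(\chi)\in\mathbb Z_{>0}\},\qquad
h(\chi)=\sum_{i:\ \delta_i(\chi)>0}\big(\lfloor\delta_i(\chi)\rfloor+\lceil\delta_i(\chi)\rceil-1\big).$$
Adding $\alpha_i$ raises $\delta_i$ by one and fixes the other $\delta_m$. Hence
$$h(\chi+\alpha_i)-h(\chi)=\begin{cases}0&\delta_i(\chi)<0,\\ 1&\delta_i(\chi)=0,\\ 2&\delta_i(\chi)>0,\end{cases}\tag{2}$$
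and $J$ changes only in the middle case.

Call $\chi$ *balanced* if $0\le\delta_i(\chi)\le1$ for all $i$. For $I\subset\Delta_d$ there is a unique balanced $\chi_{d,I}$ with $|\chi_{d,I}|=d$ and $J(\chi_{d,I})=I$. It satisfies $h(\chi_{d,I})=|I|$.

Let $\phi_N$ be the full $\ell$-adic parameter of $\mathrm{St}$. Its monodromy is $\sum N_i$, where $N_i:\sigma_i\to\sigma_{i+1}(-1)$ is the identity. View $\phi_N$ as a parameter of $G$ by Shapiro's lemma, and compose with $V$ to obtain a representation $V(\phi_N)$ of $W_E$.

The torus $\mathrm{Aut}(\phi)=\mathbb G_m^s\subset\widehat G$ gives a grading $V=\bigoplus_{\lambda\in\mathbb Z^s}V_\lambda$. Since $N_i$ has weight $-\alpha_i$, the group $W_E$ maps $V_\lambda$ into the sum of the $V_{\lambda-\sum m_i\alpha_i}$ with all $m_i\ge0$.

### 1.3. The new result

**Theorem 1.** *Let $d,d'\in\mathbb Z$, let $I\subset\Delta_d$, and put $\chi=\chi_{d,I}$. For $k\in\mathbb Z$ and $J\subset\Delta_{d'}$, let $V_{k,J}$ be the sum of the $V_\lambda$ with*
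$$|\lambda|=d'-d,\qquad h(\chi+\lambda)=k+|I|,\qquad J(\chi+\lambda)=J.$$
*By (2), this is naturally a subquotient of $V(\phi_N)$. There is an isomorphism of $G_{d'}\times W_E$-representations*
$$H^k\big(R\Gamma(d,d',V)[\pi^d_I]\big)\;\cong\;\bigoplus_{J\subset\Delta_{d'}}\pi^{d'}_J\boxtimes V_{k,J}.$$
*As a complex of $G_{d'}$-representations, $R\Gamma(d,d',V)[\pi^d_I]$ is the direct sum of its shifted cohomology groups.*

The representation $V$ need not be minuscule, and no semisimplification is taken.

**Corollary.** *Suppose $\gcd(d,n)=1$ and $V$ is minuscule. Then Theorem 1 computes $H^q_c(\mathrm{Sht},\Lambda)\otimes_{G_d}\rho$ for every $q$ and every irreducible $\rho$. At every level, $H^q_c(\mathrm{Sht},\Lambda)=0$ for $q<\dim\mathrm{Sht}$.*

*Proof.* Here $G_d$ is the unit group of a division algebra, so every irreducible $\rho$ is some $\pi^d_\emptyset$. Decomposing $\mathrm{Sht}$ by the valuation of the determinant shows that $H_c^q$ is compactly induced from the maximal compact subgroup of $G_d$. It is therefore projective, and higher Tor groups vanish. At finite level it is finitely generated [FS, IX.3.1], so it has an irreducible quotient if it is nonzero. The vanishing now follows from $h\ge0$. ∎

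**Example 1.** The case of [N1] is $V=\mathrm{std}^\vee$ tensored with $m$ inverse determinants, with $d=1+mn$ and $d'=0$. The vectors $\chi+\lambda$ are $e_1-e_{k+1}$ for $0\le k<s$. So $H^k$ is $\pi^0_{\{1,\dots,k\}}\boxtimes\sigma_{k+1}^\vee$, twisted by the determinant characters. This is the Boyer–Nguyen formula in our normalization.

**Example 2.** Take $F=\mathbb Q_p$, $n=5$, $d=2$, $d'=0$, $\tau=1$ and $V=\wedge^2\mathrm{std}^\vee$. We obtain the cohomology of the open locus in $\mathrm{Gr}(2,5)$ where the modification of $\mathcal O^5$ is $\mathcal O(2/5)$. Writing $\pi_{13}$ for $\pi^0_{\{1,3\}}$, and so on, the nonzero groups are:

| $q$ | $H^q_c$ |
|---|---|
| 6 | $\mathrm{St}\boxtimes M$ |
| 7 | $(\pi_1\oplus\pi_3)(-2)$ |
| 8 | $(\pi_{13}\oplus\pi_{34})(-3)$ |
| 9 | $(\pi_{123}\oplus\pi_{134})(-4)$ |
| 10 | $\Lambda(-5)$ |
| 12 | $\Lambda(-6)$ |

Here $M$ is an extension of $\Lambda(-1)$ by $\Lambda$ with nonzero monodromy.

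**Method.** On sheaves with parameter $\phi$, the central twist $T_{\det}$ factors as $L_1^g\cdots L_s^g$ for commuting autoequivalences $L_i$. All Hecke operators are built from the $L_i$. We show that the $L_i$ commute with a geometric form of parabolic induction. The two sequences (1) then give a recursion for the semistable stalks. In certain degrees the recursion leaves one shift undetermined, and we fix it using a Shimura variety.

## 2. Results used

Let $\mathfrak o$ be the ring of integers of $\mathbb Q_\ell(\sqrt p)$. Facts (F1) and (F2) hold for $D_{\rm lis}(\mathrm{Bun}_n,-)$ with coefficients $\mathfrak o$ or $\Lambda$.

**(F1)** [FS, VII.7] Sheaves on the Harder–Narasimhan stratum of a point $b$ are complexes of smooth representations of $G_b$, the product of the automorphism groups of the graded pieces. The stalk functor $i_b^*$ has a left adjoint, so it preserves limits. Write $i_{b!}$ for extension by zero. An object is compact if and only if it has finitely many nonzero stalks, all compact. It is ULA if and only if the invariants of each stalk under each open pro-$p$ subgroup form a perfect complex.

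**(F2)** [FS, IX.2, IX.6] The functor $T_V$ preserves limits, colimits, compact objects and ULA objects. Forgetting Weil actions, it has $T_{V^\vee}$ as left and right adjoint, and it commutes with $\mathbb D=R\mathcal Hom(-,\Lambda)$.

Let $\mathrm{std}$ be the standard representation of the factor of $\widehat G$ indexed by $F\subset\overline{\mathbb Q}_p$. The operator $T=T_{\rm std}$ carries a $W_F$-action. It is pull-push from $\mathcal E'$ to $\mathcal E$ along the stack of inclusions $\mathcal E'\subset\mathcal E$ of colength one, followed by $[n-1](\frac{n-1}2)$. The operator $T_{\det}$ is pushforward along $\mathcal E\mapsto\mathcal E\otimes\mathcal O(1)$.

A character $\omega$ of $F^\times$ gives a local system $\omega(\det)$ on $\mathrm{Bun}_n$. By local class field theory, tensoring with it commutes with Hecke operators up to the corresponding twist of the Weil action. In particular,
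$$T(A\otimes|\det|^a)\cong TA\otimes|\det|^a\,(a).\tag{3}$$
Theorem 1 is thus compatible with twisting $\tau$. **We assume from now on that $\tau$ has $\ell$-integral central character.** All $\pi^d_I$ are then integral [DHKM, Corollary 1.6].

**(F3)** [FS, X.1] Perfect complexes on the stack of $L$-parameters act on $D_{\rm lis}(\mathrm{Bun}_n,\Lambda)$. The vector bundle attached to $V$, with its tautological $W_E$-action, acts as $T_V$.

**(F4)** [FS, IX.7.2], [HKW, Theorem 6.6.1] For a composition $(n_1,\dots,n_r)$ of $n$, put
$$n_{>k}=\sum_{m>k}n_m,\qquad n_{<k}=\sum_{m<k}n_m,\qquad a_k=\tfrac12(n_{>k}-n_{<k}).$$
Let $\eta_b=\prod_k|\mathrm{Nrd}_k|^{a_k}$, formed from the Harder–Narasimhan ranks of $b$ in order of decreasing slope. For irreducible $\rho$, the Fargues–Scholze parameter of $i_{b!}(\eta_b\otimes\rho)$ is the sum of the usual semisimple parameters of the factors of $\rho$.

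We also need two facts about the Lubin–Tate tower. Conventions in the literature differ by twists and contragredients. These are fixed here by the fact that Hecke operators preserve parameters.

**(LT1)** [Bo] If $s=2$, the cohomology of $j_0^*T_{\mathrm{std}^\vee}j_{1!}\pi^1_\emptyset$ consists of $\mathrm{St}^{\oplus g}$ in degree $0$ and $(\pi^0_{\{1\}})^{\oplus g}$ in degree $1$.

**(LT2)** [Da, Théorème A] The monodromy operator on $H^*(j_1^*Tj_{0!}\mathrm{St})$ satisfies $N^{s-1}\neq0$.

## 3. The operators $L_\chi$

Let $\mathcal X$ be the connected component of the stack of parameters containing $\phi$. Let $\mathfrak m\subset\mathcal O(\mathcal X)$ be the maximal ideal of $\phi$, let $R$ be the completion at $\mathfrak m$, and put $\widehat{\mathcal X}=\mathcal X\otimes_{\mathcal O(\mathcal X)}R$. The ring of functions on $\widehat{\mathcal X}$ is $R$, so this stack is connected.

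Let $\mathcal C_\phi$ be the category of compact ULA objects killed by a power of $\mathfrak m$. Their stalks have total cohomology of finite length, and their endomorphism algebras are finite-dimensional. The category contains every $j_{d!}\pi^d_I$.

**Lemma 2.** *The universal Weil–Deligne representation on $\widehat{\mathcal X}$ is $\bigoplus_i\mathcal L_i\otimes\sigma_i$, for line bundles $\mathcal L_i$. An element $w\in W_F$ of degree $v(w)$ acts on the $i$-th summand by $u_i^{v(w)}\otimes\sigma_i(w)$, with $u_i\in1+\mathfrak mR$. The monodromy is $\sum y_i\otimes N_i$, for maps $y_i:\mathcal L_i\to\mathcal L_{i+1}$.*

*Proof.* The Weil action factors through a quotient $W$ of $W_F$ by an open subgroup of inertia. Some power $z$ of Frobenius is central in $W$. For $a\in\Lambda^\times$, the algebra $\Lambda[W]/(z-a)$ is semisimple. Extracting a root of $z/a$ identifies the $(z-a)$-adic completion of $\Lambda[W]$ with
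$$\prod_\sigma\mathrm{End}(\sigma)[[u-1]],\qquad w\mapsto \big(u^{v(w)}\sigma(w)\big)_\sigma,$$
where $\sigma$ runs over the irreducible representations with $\sigma(z)=a$.

The characteristic polynomial of $z$ has coefficients in the complete local ring $R$. By Cayley–Hamilton, the universal representation is a module over a finite product of these completions. By Morita equivalence it has the form $\bigoplus_\sigma\mathcal L_\sigma\otimes\sigma$.

The ranks of the $\mathcal L_\sigma$ can be read at $\phi$. They are one for $\sigma=\sigma_i$ and zero otherwise. Finally, the monodromy is an equivariant map to the $(-1)$-twist, so it has the stated form. ∎

Base change to $R$ does not change the category of $\mathfrak m$-power torsion objects. So by (F3), the line bundle $\bigotimes\mathcal L_i^{\chi_i}$ acts on such objects by an autoequivalence $L_\chi$, and $L_\chi L_\psi\cong L_{\chi+\psi}$. The $y_i$ give commuting natural maps $L_{\chi+\alpha_i}\to L_\chi$. For $A\in\mathcal C_\phi$ we have
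$$T_VA\cong\bigoplus_\lambda L_\lambda A\otimes V_\lambda.\tag{4}$$
In particular $L_\chi$ preserves $\mathcal C_\phi$ and raises the degree of the support by $|\chi|$. Also $L_{(g,\dots,g)}\cong T_{\det}$. We write $L_i=L_{e_i}$.

Suppose $\mathrm{End}(A)=\Lambda$. Then the $u_i$ act as $1$. By $\mathbb G_m^s$-equivariance, the component of $w\in W_E$ in (4) from $\lambda$ to $\lambda-\sum m_i\alpha_i$ is
$$y_1^{m_1}\cdots y_{s-1}^{m_{s-1}}\otimes\big(\text{the same component of }w\text{ on }V(\phi_N)\big).\tag{5}$$
Only components with all $m_i\ge0$ occur.

As in [AL] and [N2], one can recover $L_i$ from the Weil action on $T$. Choose $\epsilon_i\in\Lambda[W_F]$ acting as a rank one projector on $\sigma_i$ and as zero on the other $\sigma_m$. Write $X[\epsilon_i^{-1}]$ for the colimit of $X$ along $\epsilon_i$. Then
$$(TA)[\epsilon_i^{-1}]\cong L_iA\qquad(A\in\mathcal C_\phi).\tag{6}$$
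Indeed, the action on $\bigoplus L_mA\otimes\sigma_m$ is triangular. On the $m$-th diagonal block, $\epsilon_i$ acts by a matrix over an Artinian quotient of $R$ that lifts $\sigma_m(\epsilon_i)$. By Fitting's lemma, its invertible part is free of rank one if $m=i$, and is zero otherwise.

All of this applies to $\phi_S=\bigoplus_{m\in S}\sigma_m$ for an interval $S\subset[1,s]$, with the same elements $\epsilon_i$. For $A\in\mathcal C_{\phi_S}$ and $i\notin S$, the left side of (6) is zero.

## 4. Compatibility with parabolic induction

### 4.1. Coefficients

We construct Eisenstein series using the six operations on $\widehat D(Y)=\lim_mD_{\text{ét}}(Y,\mathfrak o/\ell^m)$ [Sc, §26]. On $\mathrm{Bun}_n$ and its strata, define
$$\mathrm{rat}(A)=\big(\lim_mA/\ell^m\big)\otimes_{\mathfrak o}\Lambda,$$
with the limit taken in $D_{\rm lis}(-,\mathfrak o)$. By (F1) and (F2), $\mathrm{rat}$ commutes with stalks and with Hecke operators. If $A\in D_{\rm lis}(\mathrm{Bun}_n,\mathfrak o)$ is ULA, with completion $\widehat A$, then $\mathrm{rat}(\widehat A)=A\otimes\Lambda$, because perfect complexes are complete.

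Let $\mathcal K_n^\circ$ be the category of compact ULA objects over $\mathfrak o$. Let $\mathcal K_n$ consist of the direct summands of the objects $A\otimes\Lambda$ with $A\in\mathcal K_n^\circ$. By compactness, $\mathcal K_n$ is the idempotent completion of $\mathcal K_n^\circ\otimes\Lambda$. It is stable under Hecke operators. It is also stable under cones: after scaling, a map $A\otimes\Lambda\to B\otimes\Lambda$ is defined over a finite extension of $\mathfrak o$, and we can restrict scalars to $\mathfrak o$.

**Lemma 3.** *If $\pi$ is an integral irreducible representation of $G_d$, then $j_{d!}\pi\in\mathcal K_n$.*

*Proof.* The representation $\pi$ has a finite resolution by finitely generated projectives. So it lies in the thick subcategory generated by $P\otimes\Lambda$, where $P=\text{c-Ind}_K^{G_d}\mathfrak o$ for a small open pro-$p$ subgroup $K$.

By [DHKM, Theorem 1.2], there are elements $z_1,\dots,z_t$ of the Bernstein centre over $\mathfrak o$ such that $P$ is admissible over $\mathfrak o[z_1,\dots,z_t]$. Since $\pi$ is integral, there are monic $f_m\in\mathfrak o[X]$ such that $f_m(z_m)$ kills $\pi$.

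Let $\mathrm{Kos}$ be the Koszul complex functor for the elements $f_m(z_m)$. Then $j_{d!}\mathrm{Kos}(P)$ is compact and ULA. Hence $j_{d!}\mathrm{Kos}(\pi)\in\mathcal K_n$. Finally, $\pi$ is a summand of $\mathrm{Kos}(\pi)$. ∎

### 4.2. The product

Fix a composition $(n_1,\dots,n_r)$ of $n$. Let $\mathrm{Bun}_P$ classify flags of subbundles $\mathcal E^1\subset\dots\subset\mathcal E^r=\mathcal E$ with graded pieces of ranks $n_k$. Consider
$$\prod_k\mathrm{Bun}_{n_k}\xleftarrow{\ \mathfrak q\ }\mathrm{Bun}_P\xrightarrow{\ \mathfrak p\ }\mathrm{Bun}_n.$$
The map $\mathfrak p$ is representable in locally spatial diamonds, and $\mathfrak p_!$ is defined; see [Ha], [HHS]. For $A_k\in\mathcal K^\circ_{n_k}$ supported in degree $d_k$, put
$$A_1*\dots*A_r=\mathrm{rat}\ \mathfrak p_!\mathfrak q^*\Big(\boxtimes_k\ \widehat A_k\otimes|\det|^{a_k}[-2a_kd_k]\Big).$$
This functor is $\mathfrak o$-multilinear, so it extends to $A_k\in\mathcal K_{n_k}$. It has two immediate properties.

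* Its stalk at $\mathcal E$ vanishes unless $\mathcal E$ has a flag with graded ranks $n_k$ and degrees $d_k$.
* Applying $T_{\det}$ to every $A_k$ applies $T_{\det}$ to the product, since $\sum a_kn_k=0$.

**Lemma 4.**

(a) *Let $\mathcal G_1,\dots,\mathcal G_r$ be semistable bundles of ranks $n_k$, degrees $d_k$ and non-increasing slopes. Let $\rho_k$ be integral irreducible representations of their automorphism groups. Let $b$ be the class of $\bigoplus\mathcal G_k$, and let $Q\subset G_b$ be the stabilizer of the evident flag. Then $j_{d_1!}\rho_1*\dots*j_{d_r!}\rho_r$ is a shift of*
$$i_{b!}\big(\eta_b\otimes\mathrm{Ind}_Q^{G_b}(\boxtimes\rho_k)\big),$$
*with normalized induction. If all slopes are equal, it is $j_{d!}(\rho_1\times\dots\times\rho_r)$, where $d=\sum d_k$.*

(b) *The object $T(A_1*\dots*A_r)$ has a finite $W_F$-equivariant filtration with graded pieces $A_1*\dots*TA_k*\dots*A_r$, for $1\le k\le r$.*

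Part (b) is the simplest case of a filtration going back to Laumon and Braverman–Gaitsgory, and studied on the Fargues–Fontaine curve by Hamann [Ha].

*Proof.* It suffices to give functorial constructions with integral coefficients.

(a) By the slope condition, flags with these graded pieces split v-locally. Their stack is therefore the classifying stack of the flag stabilizer in $\mathrm{Aut}(\bigoplus\mathcal G_k)$. This stabilizer contains the connected unipotent part of the automorphism group. So $\mathfrak p$ maps this stack to the stratum $b$ with profinite fibre $G_b/Q$, and $\mathfrak p_!$ is unnormalized induction.

On the Levi factor of $Q$ we have $\prod|\mathrm{Nrd}_k|^{a_k}=\eta_b\delta_Q^{1/2}$, where $\delta_Q$ is the modulus character. For equal slopes, $\eta_b=1$ and $\sum a_kd_k=0$.

(b) By base change, $T\mathfrak p_!\mathfrak q^*$ is computed on the stack of inclusions $\mathcal E'\subset\mathcal E$ of colength one at a divisor $x$, together with a flag in $\mathcal E'$. Stratify this stack by the least $k$ such that the line $\mathcal E/\mathcal E'\subset\mathcal E'(x)|_x$ lies in the $k$-th step of the flag.

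The $k$-th stratum equivalently classifies a flag $\mathcal E^\bullet$ in $\mathcal E$ and a rank one quotient map on $\mathcal E|_x$ that kills $\mathcal E^{k-1}$ and is surjective on $\mathcal E^k$. On this stratum only the $k$-th graded piece is modified. Once the flag and the modification of that piece are given, the quotient maps form an affine space of dimension $n_{>k}$.

Integrating over this affine bundle gives $\mathfrak p_!\mathfrak q^*$ applied to the Hecke operator in the $k$-th variable, with the extra shift and twist
$$[\,n-n_k-2n_{>k}\,]\Big(\frac{n-n_k}2-n_{>k}\Big)=[-2a_k](-a_k).$$
The twist cancels against (3). The shift accounts for the change from $d_k$ to $d_k+1$ in the definition of the product. Excision gives the filtration. It is $W_F$-equivariant because the construction takes place over $\mathrm{Div}^1$. ∎

**Proposition 5.** *Let $S_1,\dots,S_r$ be intervals partitioning $[1,s]$, listed in any order. Let $\pi_k$ be an irreducible representation of $\mathrm{GL}_{g|S_k|}(F)$ with parameter $\phi_{S_k}$, and put $\Pi=\pi_1\times\dots\times\pi_r$.*

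(a) *For every $\chi\in\mathbb Z^s$,*
$$L_\chi j_{0!}\Pi\cong (L_{\chi|S_1}j_{0!}\pi_1)*\dots*(L_{\chi|S_r}j_{0!}\pi_r).$$

(b) *Suppose $i\in S_k$ and $i+1\in S_m$. Then $j_{|\chi|}^*L_\chi j_{0!}\Pi=0$ if $k<m$ and $\delta_i(\chi)>0$, and also if $k>m$ and $\delta_i(\chi)<0$.*

*Proof.* (a) The factors lie in the categories $\mathcal K_{g|S_k|}$, by Lemma 3 and (4). The case $\chi=0$ is Lemma 4(a).

Assume the formula for $\chi$. Apply $T$ and invert $\epsilon_i$. By (6), the only graded piece of Lemma 4(b) that survives is the one with $i\in S_k$. This gives the formula for $\chi+e_i$. Compatibility with $T_{\det}^{-1}$ gives it for $\chi-(g,\dots,g)$. These two moves reach all of $\mathbb Z^s$.

(b) Factors belonging to non-adjacent intervals commute under $\times$ [Ze]. If $k<m$, we can therefore reorder the product so that all intervals in $[1,i]$ come first. By (a), every bundle in the support then has a subbundle of rank $gi$ and degree $\chi_1+\dots+\chi_i$. This subbundle is destabilizing if $\delta_i(\chi)>0$. If $k>m$, put the intervals in $[i+1,s]$ first and argue in the same way. ∎

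## 5. The twists of the Steinberg sheaf

Put $\mathcal F_\chi=L_\chi j_{0!}\mathrm{St}$. We use the same notation for subintervals of $[1,s]$.

**Theorem 6.**

(a) *For $I\subset\Delta_d$, we have $\mathcal F_{\chi_{d,I}}\cong j_{d!}\pi^d_I[-|I|]$.*

(b) *For every $\chi$ with $|\chi|=d$, we have $j_d^*\mathcal F_\chi\cong\pi^d_{J(\chi)}[-h(\chi)]$.*

The proof occupies this section and the next. We start with a formal lemma.

**Lemma 7.** *Let $X,Y\in\mathcal C_\phi$ be nonzero. Suppose there are exact triangles*
$$Y\to j_{d!}P\to X,\qquad X\to j_{d!}Q\to Y,$$
*where $P,Q$ are representations and $P$ is nonsplit of length two. Then $Y$ and $X$ are the extensions by zero of the irreducible subrepresentation and the irreducible quotient of $P$, respectively.*

*Proof.* At any point $b$ other than $\mathcal E_d$, we have $i_b^*X\cong i_b^*Y[1]\cong i_b^*X[2]$. These complexes are bounded, so they vanish.

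We may thus regard $X$ and $Y$ as bounded complexes of representations of $G_d$. The two long exact sequences show that the top cohomological degree of $X\oplus Y$ cannot be positive, and that the bottom degree cannot be negative. So $0\to Y\to P\to X\to0$ is an exact sequence of nonzero representations. ∎

We prove Theorem 6 by induction on $s$, for all integral $\tau$ at once. Steps 1–3 are empty for $s=1$.

### Step 1. We have $\mathcal F_{\alpha_i}\cong j_{0!}\pi^0_{\{i\}}[-1]$.

Suppose $s=2$, and put $X_m=L_m^{-1}j_{1!}\pi^1_\emptyset$ for $m=1,2$. Then
$$T_{\mathrm{std}^\vee}j_{1!}\pi^1_\emptyset\cong X_1^{\oplus g}\oplus X_2^{\oplus g}.$$
Every subsheaf of colength one in $\mathcal O(1/n)$ is semistable, so both $X_m$ are extensions by zero from $[*/G_0]$. Both are nonzero. By (LT1), they are $j_{0!}\mathrm{St}$ and $j_{0!}\pi^0_{\{1\}}[-1]$ in some order.

Since $X_2=L_{\alpha_1}X_1$, Proposition 5(b) gives
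$$R\mathrm{Hom}\big(X_1,j_{0!}(\tau_1\times\tau_2)\big)=R\mathrm{Hom}\big(X_2,L_{\alpha_1}j_{0!}(\tau_1\times\tau_2)\big)=0.$$
But $\pi^0_{\{1\}}$ embeds in $\tau_1\times\tau_2$. Hence $X_1=j_{0!}\mathrm{St}$, and $\mathcal F_{\alpha_1}=X_2$ is as claimed.

Suppose $s\ge3$, and choose $m\ne i$ with $0<m<s$. Apply $L_{\alpha_i}j_{0!}[1]$ to the sequences (1) for $d=0$, $I=\emptyset$ and the cut $m$. By Proposition 5(a), induction and Lemma 4(a), the middle terms become those of (1) for $I=\{i\}$ and the cut $m$. Lemma 7 gives the claim.

### Step 2. The recursion.

Let $\chi',\chi''$ be the restrictions of $\chi$ to $[1,i]$ and $[i+1,s]$. Apply $L_\chi j_{0!}$ to (1) with $I=\emptyset$. By Step 1 and Proposition 5(a), we obtain exact triangles
$$\mathcal F_{\chi+\alpha_i}[1]\to\mathcal F_{\chi'}*\mathcal F_{\chi''}\to\mathcal F_\chi,\tag{7}$$
$$\mathcal F_\chi\to\mathcal F_{\chi''}*\mathcal F_{\chi'}\to\mathcal F_{\chi+\alpha_i}[1].\tag{8}$$
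With $d=|\chi|$, Proposition 5(b) now gives
$$j_d^*\mathcal F_{\chi+\alpha_i}\cong\begin{cases}j_d^*\mathcal F_\chi[-2]&\text{if }\delta_i(\chi)>0,\\ j_d^*\mathcal F_\chi&\text{if }\delta_i(\chi)<0.\end{cases}\tag{9}$$
These moves connect every $\chi$ to a balanced vector, and they agree with (2). Thus part (a) in degree $d$ implies part (b) in degree $d$. If (a) holds up to a common shift, then (b) holds up to the same shift.

### Step 3. The case $\Delta_d\neq\emptyset$.

Fix $i\in\Delta_d$. Every balanced vector of degree $d$ is $\chi$ or $\chi+\alpha_i$, where $\chi=\chi_{d,I}$ and $i\notin I$.

The restrictions $\chi',\chi''$ are balanced and have the same slope. By induction and Lemma 4(a), the middle terms of (7) and (8) are $j_{d!}(\pi'\times\pi'')[-|I|]$ and $j_{d!}(\pi''\times\pi')[-|I|]$. Lemma 7 and (1) prove (a) for both $\chi$ and $\chi+\alpha_i$.

In particular, Theorem 6 now holds for $d=0$. For $s=1$ that case is the definition.

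### Step 4. The case $\gcd(d,s)=1$, up to a shift.

Let $\chi=\chi_{d,\emptyset}$, so that $0<\delta_i(\chi)<1$ for all $i$. We claim that $\mathcal F_\chi$ vanishes outside the semistable locus.

Suppose not. Choose a non-semistable point $b$ whose Harder–Narasimhan polygon is maximal among the points with nonzero stalk. Then $\mathcal F_\chi$ is extended by zero from an open substack in which $b$ is closed. Hence
$$R\mathrm{Hom}(\mathcal F_\chi,i_{b!}-)=R\mathrm{Hom}(i_b^*\mathcal F_\chi,-).$$

An irreducible quotient of the top cohomology of $i_b^*\mathcal F_\chi$ embeds in some $\eta_b\otimes\mathrm{Ind}_Q^{G_b}(\boxtimes_{k=1}^r\rho_k)$ as in Lemma 4(a), with the $\rho_k$ cuspidal and $r\ge2$. By (F4), the parameters of the $\rho_k$ are $\phi_{S_k}$ for intervals $S_k$ partitioning $[1,s]$. For $s=1$ this is already a contradiction.

By induction, $j_{d_k!}\rho_k\cong\mathcal F_{\psi|S_k}$ for a suitable $\psi\in\mathbb Z^s$ with $|\psi|=d$. Let $\Pi$ be the product of the Steinberg representations of $S_1,\dots,S_r$, in this order. Lemma 4(a) and Proposition 5(a) show that
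$$R\mathrm{Hom}(\mathcal F_\chi,L_\psi j_{0!}\Pi)\ne0.\tag{10}$$

Consider the numbers $\delta_i(\psi)$ at the cut points $i$ of the partition. They are not all zero, because the slopes are not all equal.

If their maximum is positive, let $i$ be the first cut point attaining it. The interval ending at $i$ has larger slope than the interval starting at $i+1$, so it comes earlier in $\Pi$. Also $\delta_i(\psi-\chi+\alpha_i)>0$. By Step 1 and Proposition 5(b), the complex (10) equals
$$R\mathrm{Hom}\big(\pi^0_{\{i\}}[-1],\,j_0^*L_{\psi-\chi+\alpha_i}j_{0!}\Pi\big)=0.$$

Otherwise their minimum is negative. Let $i$ be the first cut point attaining it. The interval ending at $i$ now comes later in $\Pi$ than the one starting at $i+1$, and $\delta_i(\psi-\chi)<0$. So (10) equals
$$R\mathrm{Hom}\big(\mathrm{St},\,j_0^*L_{\psi-\chi}j_{0!}\Pi\big)=0.$$
Both cases contradict (10), which proves the claim.

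Thus $\mathcal F_\chi=j_{d!}C$, and all constituents of $H^*(C)$ are the cuspidal representation $\rho=\pi^d_\emptyset$. Moreover $R\mathrm{End}(C)=R\mathrm{End}(\mathrm{St})$, which vanishes in negative degrees and is $\Lambda$ in degree zero.

Let $t$ and $t'$ be the top and bottom degrees of $C$. A surjection $H^t(C)\to\rho$ and an injection $\rho\to H^{t'}(C)$ give a nonzero map $C\to C[t'-t]$. Hence $t=t'$ and this map is invertible. We conclude that
$$\mathcal F_\chi\cong j_{d!}\rho[c]\quad\text{for an integer }c=c(\tau,d).\tag{11}$$

## 6. The shift is zero

Keep the notation of Step 4. Applying $T_{\det}$ shows that $c$ depends only on $d$ modulo $n$. We may therefore assume $0<d<n$.

Take $V=\wedge^d\mathrm{std}$. Its weights are the $\lambda$ with $0\le\lambda_i\le g$ and $|\lambda|=d$. They include $\chi$, whose entries are $\lfloor d/s\rfloor$ or $\lceil d/s\rceil$. By (4), Step 2, Step 3 and (11),
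$$j_d^*T_Vj_{0!}\mathrm{St}\cong\bigoplus_\lambda\rho[c-h(\lambda)]\otimes V_\lambda,\tag{12}$$
$$j_0^*T_{V^\vee}j_{d!}\rho\cong\bigoplus_\lambda\pi^0_{J(\chi-\lambda)}[-c-h(\chi-\lambda)]\otimes (V_\lambda)^\vee.\tag{13}$$
The lowest degree of (12) is $-c$. So $c$ is unchanged when $\tau$ is twisted by an integral unramified character.

We prove that $c(\tau^\vee,d)=-c(\tau,d)$ and that $c(\tau,d)\ge0$ for all $\tau$. Together these give $c=0$ and complete the induction. The idea of combining duality with uniformization is due to Hansen [H1], in the case of supercuspidal parameters.

### 6.1. Duality

By (F2) and the identity $\mathbb Dj_{d!}\rho=j_{d*}\rho^\vee$,
$$R\mathrm{Hom}\big(j_d^*T_Vj_{0!}\mathrm{St}^\vee,\rho^\vee\big)\cong R\mathrm{Hom}\big(j_0^*T_{V^\vee}j_{d!}\rho,\mathrm{St}\big).\tag{14}$$
An irreducible cuspidal representation of $G_d$ has self-extensions exactly in degrees $0$ and $1$. By (12) for $\tau^\vee$, the top degree of the left side is therefore $1+c(\tau^\vee,d)$.

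For the right side, put $\alpha_J=\sum_{i\in J}\alpha_i$. Theorem 6 in degree zero gives
$$R\mathrm{Hom}(\pi^0_J,\mathrm{St})=R\mathrm{Hom}(\mathrm{St},j_0^*\mathcal F_{-\alpha_J})[-|J|]=R\mathrm{End}(\mathrm{St})[-|J|].$$
By (11), $R\mathrm{End}(\mathrm{St})=R\mathrm{End}(\rho)$. We always have $h(\psi)\ge|J(\psi)|$, with equality for $\psi=0$. So by (13), the top degree of the right side of (14) is $1-c(\tau,d)$. Hence $c(\tau^\vee,d)=-c(\tau,d)$.

### 6.2. The inequality $c\ge0$

Choose a totally real field $F^+\ne\mathbb Q$ with a place $v$ such that $F_v^+=F$. Choose an imaginary quadratic field $K_0$ in which $p$ splits. Let $\mathbf G$ be the group of unitary similitudes, with rational multiplier, of a hermitian space over $F^+K_0$ of signature $(d,n-d)$ at one real place and $(0,n)$ at the others. Choose $\mathbb C\cong\overline{\mathbb Q}_p$ so that the distinguished real place induces $v$.

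The associated Shimura varieties are projective of dimension $D=d(n-d)$. Write $\mathbf G(\mathbb A_f)=G_0\times G'$, where $G_0=\mathrm{GL}_n(F)$ is the factor at $v$. For a small compact open $K'\subset G'$, let $\mathcal S$ be the Shimura variety over $\mathbb C_p$ with level $K'$ and infinite level at $G_0$, viewed as a diamond. We use two standard theorems.

**Uniformization** ([RZ, Chapter 6], [SW, Lecture 24]; see also [DvHKZ]). There is an inner form $\mathbf H$ of $\mathbf G$, compact modulo centre at infinity, with $\mathbf H(\mathbb A_f)=G_d\times G'$. The basic locus $U\subset\mathcal S$ is open, and there is a $G_0$-equivariant isomorphism, compatible with change of $K'$,
$$U\cong(\mathcal M\times Y)/G_d,\qquad Y=\mathbf H(\mathbb Q)\backslash\mathbf H(\mathbb A_f)/K'.$$
Here $\mathcal M$ classifies minuscule modifications $\mathcal E_0\subset\mathcal E_d$, for a suitable identification of the factor at $v$ with $\mathrm{GL}_n(F)$. The set $Y$ is profinite. Since $p$ splits in $K_0$, only the EL form of the local moduli problem is involved.

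**Vanishing** [LS]. If $\xi$ is an algebraic representation of $\mathbf G$ whose constituents have regular highest weight, then the cohomology of the Shimura variety with coefficients in $\xi$ vanishes in degrees below $D$.

Fix such a nonzero $\xi$ over $\mathbb Q_\ell$, and a $K'$-stable $\mathfrak o$-lattice $\xi^\circ$. It defines compatible local systems on $\mathcal S$ and $Y$. Let $\mathcal A^\circ$ be the pushforward of $\xi^\circ$ along $[Y/G_d]\to[*/G_d]$. Then $\mathcal A=\mathrm{rat}(\mathcal A^\circ)$ is the admissible, integral representation of $G_d$ on algebraic automorphic forms of weight $\xi$ and level $K'$.

*For small $K'$, the representation $\mathcal A$ contains an unramified twist of $\rho$.* To see this, choose $f$ in the Bernstein component of $\rho$ in $C_c^\infty(G_d)$, with $f(1)\ne0$. Choose $0\ne w\in\xi_\Lambda$, and form the Poincaré series
$$x\mapsto\sum_{\gamma\in\mathbf H(\mathbb Q)}(f\otimes1_{K'})(\gamma^{-1}x)\,\gamma w .$$
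The group $\mathbf H(\mathbb Q)$ is discrete in $\mathbf H(\mathbb A_f)$. So for small $K'$, only $\gamma=1$ contributes at $x=1$. The Bernstein component of $\rho$ in $\mathcal A$ is therefore nonzero. It has finite length, so it contains an unramified twist of $\rho$, which is necessarily integral. Since $c$ is invariant under such twists, we may assume $\rho\subset\mathcal A$.

Put $\mathcal B=\mathrm{rat}(j_{d*}\mathcal A^\circ)$. We claim that the natural map
$$j_0^*T_{V^\vee}j_{d!}\mathcal A\longrightarrow j_0^*T_{V^\vee}\mathcal B\tag{15}$$
factors, in the derived category of $G_0$-representations, through a complex in degrees $\ge0$.

Let $u:[\mathcal S/G_0]\to[*/G_0]$ be the structure map over $\mathbb C_p$, and let $u_U$ be its restriction to $[U/G_0]$. The stack $[\mathcal M/(G_0\times G_d)]$ is the open part of the Hecke correspondence where both bundles are semistable. By uniformization, $[U/G_0]$ is its fibre product with $[Y/G_d]$ over $[*/G_d]$.

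Both projections of the minuscule Hecke correspondence are proper and smooth. Proper and smooth base change therefore identify (15) with $\mathrm{rat}$ applied to the map
$$u_{U!}\xi^\circ[D]\longrightarrow u_{U*}\xi^\circ[D]$$
that forgets supports. This map factors through $u_*\xi^\circ[D]$. For an open pro-$p$ subgroup $K\subset G_0$, the $K$-invariants of $\mathrm{rat}(u_*\xi^\circ)$ compute the cohomology of the Shimura variety of level $KK'$ with coefficients in $\xi_\Lambda$. The vanishing theorem proves the claim.

By (4) and (11), $j_{d!}\rho$ is a direct summand of $T_Vj_{0!}\mathrm{St}[-c]$. The composite
$$T_Vj_{0!}\mathrm{St}[-c]\to j_{d!}\rho\to j_{d!}\mathcal A\to\mathcal B$$
is nonzero, as one sees by applying $j_d^*$. By adjunction we get a nonzero map $\mathrm{St}[-c]\to j_0^*T_{V^\vee}\mathcal B$ that factors through (15). So $\mathrm{St}[-c]$, which lies in degree $c$, has a nonzero map to a complex in degrees $\ge0$. Hence $c\ge0$.

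This completes the proof of Theorem 6. ∎

## 7. Monodromy and the proof of Theorem 1

**Lemma 8.** *If $\delta_i(\chi)<0$, then $y_i:\mathcal F_{\chi+\alpha_i}\to\mathcal F_\chi$ is an isomorphism on the semistable locus.*

*Proof.* By Theorem 6(b),
$$\mathrm{Hom}(\mathcal F_{\chi+\alpha_i},\mathcal F_\chi)=\mathrm{Hom}(\mathrm{St},j_0^*\mathcal F_{-\alpha_i})=\Lambda.$$
The connecting map of (8) lies in this space. By Proposition 5(b), it is an isomorphism on the semistable locus. So it suffices to show that $y_i\ne0$.

The $L_\psi$ are equivalences commuting with $y_i$. If $y_i$ vanished for one $\chi$, it would therefore vanish for all $\chi$. The monodromy $\sum_m y_m\otimes N_m$ on $Tj_{0!}\mathrm{St}$ would then have zero $(s-1)$-st power. This contradicts (LT2). ∎

*Proof of Theorem 1.* Theorem 6(a) gives $j_{d!}\pi_I^d\cong\mathcal F_\chi[|I|]$. By (4) and Theorem 6(b),
$$R\Gamma(d,d',V)[\pi^d_I]\cong\bigoplus_{|\lambda|=d'-d}\pi^{d'}_{J(\chi+\lambda)}\big[\,|I|-h(\chi+\lambda)\,\big]\otimes V_\lambda .$$
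This proves every assertion except the identification of the Weil action, which is given by (5).

Consider a monomial in the $y_i$ from $j_{d'}^*\mathcal F_\psi$ to $j_{d'}^*\mathcal F_{\psi-\sum m_i\alpha_i}$. If the two values of $h$ differ, it induces zero on cohomology for degree reasons. If they agree, then by (2) each factor is one of the isomorphisms of Lemma 8.

It remains to normalize these isomorphisms simultaneously. For each $\psi$ of degree $d'$, let $\psi^+$ be obtained by adding the $\alpha_i$ until every negative $\delta_i$ lies in $[0,1)$. For each vector $\psi^+$ that occurs, fix an isomorphism
$$j_{d'}^*\mathcal F_{\psi^+}\cong\pi^{d'}_{J(\psi^+)}[-h(\psi^+)].$$
Transport it to $j_{d'}^*\mathcal F_\psi$ by the corresponding monomial in the $y_i$, which is invertible by Lemma 8.

If $h(\psi)=h(\psi-\alpha_i)$, then $\psi$ and $\psi-\alpha_i$ have the same $\psi^+$. Since the $y_i$ commute, every monomial that preserves $h$ now acts as the identity. By (5), $W_E$ therefore acts on the multiplicity space of $\pi^{d'}_J$ in degree $k$ as it does on the subquotient $V_{k,J}$ of $V(\phi_N)$. ∎
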